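\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}

\begin{document}

\title{A non-exact locally compact group with exact reduced $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a locally compact group $G$ whose reduced $C^*$-algebra $C^*_r(G)$ is exact, while the reduced crossed product functor $-\rtimes_r G$ is not exact. This answers a question of Kirchberg and Wassermann in the negative. The group $G$ is compactly generated, unimodular and totally disconnected, and it contains a non-exact uniform lattice. We then show that $G$ can be chosen so that $C^*_r(G)$ has the completely contractive approximation property.
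\end{abstract}

\maketitle

\section{Introduction}

In \cite{KW99a}, Kirchberg and Wassermann defined a locally compact group $G$ to be \emph{exact} if the functor $-\rtimes_r G$ preserves short exact sequences of $G$-$C^*$-algebras. Taking trivial actions, one sees that $C^*_r(G)$ is then an exact $C^*$-algebra. They proved the converse for discrete groups and left it open in general. To our knowledge, it has remained open since.

This question is an instance of a general problem: can a dynamical property of a group be read off from its operator algebra, or is the dual action needed as well? Two cases are well understood:
\begin{itemize}
\item De Ro \cite{DR23} showed that an action of a locally compact quantum group $\G$ on a von Neumann algebra is $\G$-injective exactly when its crossed product is $\check{\G}$-injective. In particular, amenability of $\G$ amounts to \emph{equivariant} injectivity of $L^\infty(\check{\G})$, that is, to injectivity together with inner amenability (see also \cite{Cr19}). The group $SL_2(\mathbb{R})$ shows that injectivity alone is not enough.
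\item A discrete group has the approximation property if and only if its reduced $C^*$-algebra has the operator approximation property \cite{HK94}. This fails for $SL_3(\mathbb{R})$ by \cite{LdlS11}.
\end{itemize}
Connected groups are exact \cite{KW99b}, so they cannot settle the matter for exactness. We settle it with a totally disconnected group:

\textbf{Theorem \ref{main} + Theorem \ref{ccap}.} \textit{There is a second countable, compactly generated, unimodular, totally disconnected locally compact group $G$ such that:
\begin{enumerate}
\item $G$ has a non-exact uniform lattice. In particular, $G$ is not exact.
\item $C^*_r(G)$ is exact.
\end{enumerate}
Moreover, $G$ can be chosen so that $C^*_r(G)$ has the completely contractive approximation property.}

Thus exactness of the reduced $C^*$-algebra does not pass to closed subgroups, and it does not provide an amenable action on a compact space (Corollary \ref{consequences}).

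The closest earlier results are the following:
\begin{itemize}
\item Anantharaman-Delaroche \cite[Theorem 7.3]{AD02} answered the question positively for groups with her property (W). Crann and Tanko \cite{CT17} identified this property with inner amenability. By our theorem, this hypothesis cannot be dropped.
\item Manor \cite{Ma21} answered it positively when $C^*_r(G)$ has a tracial state. As recalled there, Cave and Zacharias had reduced the question to unimodular totally disconnected groups.
\item Suzuki \cite{Su21} proved that locally compact groups with the approximation property are exact. By our theorem, the hypothesis cannot be replaced by the completely contractive approximation property of $C^*_r(G)$.
\item The first non-exact groups are due to Gromov \cite{Gro03}. We use the labellings from Osajda's later construction \cite{Os20}.
\end{itemize}

Let us describe the proof. Our group acts on the Cayley graph $X$ of a graphical small cancellation group. The relators are finite graphs of large girth, which makes $G$ non-exact. In Section \ref{secloc}, we show that the norm of a finite propagation operator on $X$ is almost attained near a single relator. In Sections \ref{seccodes} and \ref{secgroup}, we decorate the relators with the words of suitable linear codes. As a result, $X$ has a large compact group of symmetries, under which short paths in large relators have exponentially large orbits. In Section \ref{secexact}, we deduce that the large relators do not increase the norm of a $G$-invariant operator, uniformly over matrix coefficients. Its norm is therefore almost attained on a fixed finite set, and exactness follows. Section \ref{secccap} treats the approximation property and is not needed for Theorem \ref{main}.

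\section{Preliminaries}

\subsection{Exactness}
The symbol $\otimes$ denotes the minimal tensor product or the tensor product of Hilbert spaces. We use two known facts.
\begin{itemize}
\item[(E1)] Closed subgroups of exact groups are exact \cite{KW99b}.
\item[(E2)] A finitely generated group is exact if and only if its reduced $C^*$-algebra is exact, if and only if it has property A \cite{KW99a,HR00,Oz00}. Property A fails if the Cayley graph contains isometric copies of finite connected graphs with all degrees at least $3$ and with girths tending to infinity \cite{Wil11}.
\end{itemize}
We also need the following standard criterion.

\begin{Lem}\label{criterion}
Let $D$ be a $C^*$-algebra and let $\mcE_1\subseteq \mcE_2\subseteq\cdots$ be finite-dimensional subspaces with dense union. Assume that there are complete contractions $\theta_i$ from $\mcE_i$ into matrix algebras such that $\|z\|\le 4\|(\theta_i\otimes\id)(z)\|$ for all $m$ and all $z\in\mcE_i\otimes M_m$. Then $D$ is exact.
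\end{Lem}
\begin{proof}
The inequality persists for $z\in \mcE_i\otimes B$, where $B$ is any $C^*$-algebra. Let $J\subseteq B$ be an ideal with approximate unit $(e_j)$ and quotient map $\psi$. Applying the inequality to $z(1\otimes(1-e_j))$ and passing to the limit, we get
$$\dist(z,D\otimes J)\le 4\|(\theta_i\otimes\psi)(z)\|\le 4\|(\id\otimes\psi)(z)\|.$$
By density, the outer inequality holds on $D\otimes B$. Hence $\ker(\id\otimes\psi)=D\otimes J$.
\end{proof}

\subsection{Graphical small cancellation}
Let $S$ be a finite set. A \emph{labelled graph} is a graph $\Theta$ in which every edge has an orientation and a label in $S$. Its edge set is $E(\Theta)$. Paths may traverse edges in either direction, and they spell words in $S^{\pm1}$. A path is \emph{reduced} if it does not backtrack, and we require that reduced paths spell reduced words. \emph{Morphisms} are graph maps preserving orientations and labels. A morphism defined on a connected graph is determined by the image of one vertex.

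\begin{Def}\label{sc}
A small cancellation family is a family $\mcR$ of finite connected labelled graphs, together with integers $\delta(\Theta)\ge1$ depending only on the isomorphism class of $\Theta\in\mcR$, such that:
\begin{enumerate}
\item $\girth(\Theta)\ge100\,\delta(\Theta)$.
\item If a reduced path in $\Theta$ of length greater than $\delta(\Theta)$ spells the same word as a path in $\Theta'\in\mcR$, then some isomorphism $\Theta\to\Theta'$ carries the first path to the second.
\end{enumerate}
\end{Def}

Let $\Gamma(\mcR)$ be the group generated by $S$ whose relations are the words spelled by closed paths in members of $\mcR$. Let $X$ be its Cayley graph. A \emph{relator} is the image of a morphism $\Theta\to X$ with $\Theta\in\mcR$. Definition \ref{sc} implies the condition $Gr'(1/6)$ of \cite{Gru15}, with reduced pieces in $\Theta$ of length at most $\delta(\Theta)$. We therefore have:
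\begin{itemize}
\item[(S1)] Every morphism $\Theta\to X$ with $\Theta\in\mcR$ is an isometric embedding with convex image \cite{GS18}. In particular, $X$ has no loops, and a geodesic that meets a relator does so in a segment.
\item[(S2)] Every closed path in $X$ bounds a van Kampen diagram in which the boundary of each face maps bijectively to a simple cycle in a relator $\Theta$, and each interior arc of that face has length at most $\delta(\Theta)$ \cite[Lemma 2.13]{Gru15}.
\item[(S3)] A reduced path contained in two distinct relators $\Theta,\Theta'$ has length at most $\min(\delta(\Theta),\delta(\Theta'))$. This is immediate from Definition \ref{sc}.
\end{itemize}
Here an \emph{arc} is a maximal path whose inner vertices have degree two.

The next statement is the main labelling theorem of \cite{Os20}, applied with $\lambda=1/200$ to a subsequence of the $6$-regular graphs of \cite{LPS88}.

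\begin{Theorem}[Osajda]\label{osajda}
There are a finite set $S$, finite connected $6$-regular graphs $B_1,B_2,\dots$ labelled by $S$, and integers $1\le\delta_1<\delta_2<\cdots$ with $\girth(B_n)\ge100\,\delta_n$, such that no reduced path of length at least $\delta_n$ in $B_n$ spells the same word as a different path in $\bigsqcup_mB_m$.
\end{Theorem}

\section{Norm localisation on small cancellation groups}\label{secloc}

In this section, $X$ is the Cayley graph associated with an arbitrary small cancellation family. It is important that no constant below depends on the family.

\subsection{Geodesic triangles}
The following count goes back to Strebel \cite{St90}.

\begin{Lem}\label{triangle}
Consider a diagram as in \textup{(S2)} for a geodesic triangle, and a face of perimeter $p$ belonging to a relator $\Theta$. At most $p/2$ edges of the face lie on any one side, and at least $p-9\delta(\Theta)$ of them lie on the three sides together.
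\end{Lem}
\begin{proof}
The first claim holds because any two vertices of the face are at distance at most $p/2$.

For the second, let $D$ be the maximal subdisc containing the face. We may assume that $D$ has at least two faces. Mark the vertices of $\partial D$ where the boundary path of the diagram has a corner or makes an excursion away from $D$. An excursion is a closed path, so it contains a corner. Thus at most three vertices are marked, and $\partial D$ is geodesic between consecutive marks.

Erase the vertices of degree two in $D$. Let $i(\Pi)$ and $e(\Pi)$ be the numbers of interior and exterior arcs of a face $\Pi$. All degrees are now at least three, so Euler's formula gives
$$\sum_\Pi\big(6-i(\Pi)-2e(\Pi)\big)\ge6.$$
If $e(\Pi)=0$, then $i(\Pi)\ge100$. If $e(\Pi)\ge2$, then $i(\Pi)\ge2$. If $e(\Pi)=1$ and the exterior arc is geodesic, then $i(\Pi)\ge50$. Hence a positive term requires a marked vertex inside the exterior arc. There are at most three such terms, each at most $3$. So every term is at least $-3$, and $i(\Pi)\le9$ for all $\Pi$.
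\end{proof}

Note that an edge of one side which lies on no face is also an edge of another side. We call a reduced path \emph{transverse} if each of its subpaths contained in a relator $\Theta$ has length at most $\delta(\Theta)$.

\begin{Lem}\label{geometry}
\begin{enumerate}
\item A transverse path is the unique geodesic between its endpoints.
\item If two geodesics with the same starting point meet a relator $\Theta$, then their first vertices in $\Theta$ are at distance at most $\delta(\Theta)$.
\item Let $\gamma,\gamma',\sigma$ be the sides of a geodesic triangle, where $\sigma$ has length at most $R$ and $R\ge1$. Let $v$ be a vertex of $\gamma$ with $v\notin\gamma'$ and $d(v,\sigma)\ge3R$. Then $v$ lies in a relator $\Theta$ that meets both $\gamma$ and $\gamma'$ in segments of length at least $20\delta(\Theta)$.
\end{enumerate}
\end{Lem}
\begin{proof}
For a face, we write $p$ for its perimeter and $\delta$ for the constant of its relator, so that $p\ge100\delta$.

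(1) By induction on the length, the path consists of a geodesic followed by an edge. Together with any geodesic between the endpoints, these form a geodesic triangle. A face would satisfy $p-9\delta\le\delta+1+p/2$, which is impossible. So the diagram is a tree, and the two reduced paths coincide.

(2) We may assume that the two first vertices are distinct. Let $\gamma,\gamma'$ be the geodesics truncated at these vertices, and complete the triangle by a geodesic $\sigma\subseteq\Theta$. Since $\gamma$ and $\gamma'$ have no edges in $\Theta$, every edge of $\sigma$ lies on a face.

Such a face does not belong to $\Theta$, as otherwise $p-9\delta\le p/2$. By (S3), it has at most $\min(\delta,\delta(\Theta))$ edges on $\sigma$. By Lemma \ref{triangle}, it then has edges on both $\gamma$ and $\gamma'$. At most one face has edges on all three sides, since two such faces and the outer region would give a planar embedding of $K_{3,3}$. Hence $\sigma$ has length at most $\delta(\Theta)$.

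(3) An edge of $\gamma$ at $v$ lies on no other side, so it lies on a face. If this face meets $\sigma$, then $p/2\ge3R$. So it has at most $p/6$ edges on $\sigma$ in any case. By Lemma \ref{triangle}, it has at least $p/3-9\delta\ge20\delta$ edges on each of $\gamma$ and $\gamma'$.
\end{proof}

Write $|x|=d(1,x)$. For a relator $\Theta$, put
$$h(\Theta)=d(1,\Theta),\qquad t(\Theta)=h(\Theta)+2\delta(\Theta).$$

\begin{Def}
A vertex $v$ is deep in a relator $\Theta$ if $v\in\Theta$ and $|v|>t(\Theta)$.
\end{Def}

By Lemma \ref{geometry}(2), a geodesic from $1$ that meets $\Theta$ enters it after at most $h(\Theta)+\delta(\Theta)$ steps. So if $v$ is deep in $\Theta$, every geodesic from $1$ to $v$ ends with more than $\delta(\Theta)$ edges of $\Theta$. This has two consequences:
\begin{itemize}
\item[(D1)] A vertex is deep in at most one relator.
\item[(D2)] No vertex of a transverse path starting at $1$ is deep in a relator.
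\end{itemize}

\subsection{Localisation}
Assume now that the family is non-empty, so that every vertex lies in a relator. We write $\mathcal{N}_\rho(\Theta)$ for the set of vertices within distance $\rho$ of $\Theta$.

\begin{Lem}\label{cover}
For every integer $R\ge1$, there is a cover of the vertex set of $X$ such that:
\begin{enumerate}
\item every member is contained in $\mathcal{N}_{11R}(\Theta)$ for some relator $\Theta$;
\item every vertex belongs to at most $11R+1$ members;
\item every ball of radius $R$ is contained in a member.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $\ell(v)=\Theta$ if $v$ is deep in $\Theta$, and $\ell(v)=v$ if $v$ is deep in no relator. For each vertex $y$, choose a geodesic $\gamma_y$ from $1$ to $y$. For each value $\ell_0$ of $\ell$, take the set of all $y$ such that $\ell(\gamma_y(t))=\ell_0$ for some $t\ge|y|-11R$. These sets satisfy (1) and (2).

For (3), fix a vertex $x$. It suffices to find $t\ge|x|-10R$ such that $\ell(\gamma_y(t))$ is defined and equal to $\ell(\gamma_x(t))$ whenever $d(x,y)\le R$. If $|x|\le10R$, take $t=0$. Assume that $|x|>10R$.

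Call a relator $\Theta$ \emph{long} if it meets $\gamma_x$ in a parameter interval $[a,b]$ with $b-a\ge20\delta(\Theta)$. Call an integer \emph{bad} if it lies in $[h(\Theta),t(\Theta)]$ for some long $\Theta$. By (S3), the intervals $[a+2\delta(\Theta),b-2\delta(\Theta)]$ of distinct long relators are disjoint. Such an interval has length at least $16\delta(\Theta)$, and it is contained in $[|x|-10R,|x|]$ if $t(\Theta)\ge|x|-10R$. Each long relator accounts for at most $3\delta(\Theta)$ bad integers. So there are at most $30R/16$ bad integers $\ge|x|-10R$, and we can choose $t\in[|x|-10R,|x|-5R]$ that is not bad.

Let $d(x,y)\le R$, and suppose that $v=\gamma_x(t)$ and $v'=\gamma_y(t)$ are distinct. By Lemma \ref{geometry}(3), there are relators $\Theta\ni v$ and $\Theta'\ni v'$, with constants $\delta$ and $\delta'$, that meet both geodesics in segments of length at least $20\delta$ and $20\delta'$ respectively. As $t$ is not bad, $\ell(v)=\Theta$ and $\ell(v')=\Theta'$.

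Assume that $\Theta\ne\Theta'$, and let $[a,b]\ni t$ and $[a',b']$ be their intervals on $\gamma_x$. We have $a<t-\delta$ and $a'<t-\delta'$. By (S3), this forces $b'<t$, and then $b'\le a+\delta'$. Therefore
$$h(\Theta')+20\delta'\le b'\le h(\Theta)+\delta+\delta'.$$
The same argument on $\gamma_y$ gives $h(\Theta)+20\delta\le h(\Theta')+\delta+\delta'$. Adding these inequalities gives a contradiction. Thus $\ell(v)=\ell(v')$.
\end{proof}

An operator $T$ on $\ell^2(X)\otimes\mcH$ has \emph{propagation at most $R$} if its matrix entries satisfy $T(x,y)=0$ whenever $d(x,y)>R$. The next result is a relative form of the operator norm localisation of \cite{CTWY08}. Covers of polynomial multiplicity were used to obtain property A in \cite{Dr06}.

\begin{Prop}\label{localisation}
For every integer $R\ge1$ and every $\varepsilon>0$, there is an integer $\rho=\rho(R,\varepsilon)$, independent of the family, such that every bounded operator $T$ on $\ell^2(X)\otimes\mcH$ of propagation at most $R$ satisfies
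$$\|T\|\le(1+\varepsilon)\sup_\Theta\big\|1_{\mathcal{N}_\rho(\Theta)}T1_{\mathcal{N}_\rho(\Theta)}\big\|.$$
\end{Prop}
\begin{proof}
Choose $j$ so large that $\mu:=22jR+1\le(1+\varepsilon)^{4j}$, and put $\rho=22jR$. Let $s$ be the supremum in the statement, and let $\{Z\}$ be the cover of Lemma \ref{cover} for the radius $2jR$. Partition the vertices into sets $X_Z$ such that the $2jR$-neighbourhood of $X_Z$ lies in $Z$.

Put $Q=(T^*T)^j$ and $T_Z=1_ZT1_Z$. Then $Q1_{X_Z}=(T_Z^*T_Z)^j1_{X_Z}$, and the range of this operator is supported in $Z$. Hence
$$\|Q\xi\|^2\le\mu\sum_Z\|Q1_{X_Z}\xi\|^2\le\mu s^{4j}\|\xi\|^2$$
for all $\xi$. Since $\|Q\|=\|T\|^{2j}$, the result follows.
\end{proof}

\section{Codes on labelled graphs}\label{seccodes}

From now on, $S$, $B_n$ and $\delta_n$ are as in Theorem \ref{osajda}. Choose a finite field $\F$ with $|\F|\ge2|S|$, and put
$$A=\F^{11},\qquad q=|A|.$$
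Let $\widetilde B_n$ be the universal cover of $B_n$ and $F_n$ its group of deck transformations. We need codes on $\widetilde B_n$ that impose no constraint at the scale $\delta_n$, but are rigid along every long path. The alphabet $A$ must be the same for all $n$.

Choose pairwise distinct lines $\xi_s\subseteq\F^2$ for $s\in S^{\pm1}$, and let $P_s$ be the projection onto $\xi_s$ along $\xi_{s^{-1}}$. Define matrices over $\F[z,z^{-1}]$ by
$$M(s)=zP_s+z^{-1}P_{s^{-1}},\qquad M(s_1\cdots s_i)=M(s_i)\cdots M(s_1).$$
Then $M(s^{-1})=M(s)^{-1}$. For a reduced word $w=s_1\cdots s_i$ with $i\ge1$, the exponents of $z$ in $M(w)$ lie in $[-i,i]$. The coefficient of $z^i$ is $P_{s_i}\cdots P_{s_1}$, which has rank one and kernel $\xi_{s_1^{-1}}$.

Given $L\ge1$, let $\F(\zeta)$ be an extension of $\F$ of degree $4L+1$. We let these matrices act on $W=\F(\zeta)^2$ by substituting $z=\zeta$.

\begin{Lem}\label{independent}
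Let $0\ne\kappa\in W$, and let $w,w'$ be reduced words of length $L$ with different first letters. Write $w_i,w_i'$ for their prefixes of length $i$. Then one of the families $(M(w_i)\kappa)_{i=0}^L$ and $(M(w_i')\kappa)_{i=0}^L$ is linearly independent over $\F$.
\end{Lem}
\begin{proof}
Otherwise, $\kappa$ is annihilated by non-trivial combinations $\sum_ic_iM(w_i)$ and $\sum_ic_i'M(w'_i)$. Both involve a non-empty prefix, as $\kappa\ne0$. Their leading coefficients in $z$ therefore have rank one and distinct kernels. So we can choose a row of each such that the determinant of these two rows is a non-zero Laurent polynomial. Its exponents lie in $[-2L,2L]$, so it does not vanish at $\zeta$. Since both rows annihilate $\kappa$, this is a contradiction.
\end{proof}

\begin{Prop}\label{codes}
For every $n$, there are an integer $\delta_n^+\ge\delta_n$ and a finite $F_n$-invariant subgroup $C_n\subseteq A^{E(\widetilde B_n)}$ such that:
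\begin{itemize}
\item[(C1)] every $A$-valued function on the edges of a ball of radius $4\delta_n$ extends to an element of $C_n$;
\item[(C2)] an element of $C_n$ that vanishes on a reduced path of length $\delta_n^+$ is zero.
\end{itemize}
\end{Prop}
\begin{proof}
Fix $n$ and let $L$ be large. Let $\mathcal W$ be the space of functions $\kappa$ from the vertices of $\widetilde B_n$ to $W$ such that $\kappa(e_+)=M(s)\kappa(e_-)$ whenever $e$ is an edge from $e_-$ to $e_+$ with label $s$. This space is $F_n$-invariant. Evaluation at any vertex identifies it with $W$, so $|\mathcal W|=|\F|^{8L+2}$.

For the edges $\bar e$ of $B_n$, choose independent, uniformly random $\F$-linear maps $\chi_{\bar e}:W\to A$. Writing $\bar e$ for the image in $B_n$ of an edge $e$ of $\widetilde B_n$, put
$$c_\kappa(e)=\chi_{\bar e}(\kappa(e_-)),\qquad C_n=\{c_\kappa:\kappa\in\mathcal W\},\qquad \delta_n^+=2L.$$
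Then $C_n$ is a finite $F_n$-invariant group.

The edges of a ball of radius $4\delta_n$ have distinct images in $B_n$. So restricting $c_\kappa$ to this ball defines a uniformly random linear map from $\mathcal W$ to a space that does not depend on $L$. It is surjective with probability tending to $1$ as $L\to\infty$. There are finitely many balls modulo $F_n$, so (C1) holds with probability tending to $1$.

Next, fix $\kappa\ne0$ and a reduced path of length $2L$. By Lemma \ref{independent}, applied at the midpoint, the values of $\kappa$ at the vertices of one half of the path are linearly independent. Distinct edges with the same image in $B_n$ have distinct origins. Hence the values of $c_\kappa$ on the $L$ edges of this half are independent and uniform, and they all vanish with probability $|\F|^{-11L}$. If $B_n$ has $b$ vertices, (C2) therefore fails with probability at most
$$b\,(2|S|)^{2L}\,|\F|^{8L+2}\,|\F|^{-11L}\le b\,|\F|^{2-L}.$$
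So for large $L$, both conditions hold with positive probability.
\end{proof}

\section{Construction of the group}\label{secgroup}

\subsection{Two sequences of discrete groups}
Since $F_n$ is residually finite, it has a normal subgroup $\Lambda_n$ of finite index that acts trivially on $C_n$ and for which
$$\Theta_n=\Lambda_n\backslash\widetilde B_n\quad\text{satisfies}\quad\girth(\Theta_n)\ge100\,\delta_n^+.$$
We view the elements of $C_n$ as functions on $E(\Theta_n)$. For $c\in C_n$, let $\Theta_n^c$ be the graph $\Theta_n$ labelled by $S^+=S\times A$, where an edge $e$ with label $s$ receives the label $(s,c(e))$. For $N\in\{0,1,\dots,\infty\}$, put
$$\mcR_N=\{\Theta_n:n\le N\},\qquad\mcR_N^+=\{\Theta_n^c:n\le N,\ c\in C_n\}.$$

\begin{Lem}\label{families}
These are small cancellation families, with $\delta(\Theta_n)=\delta_n$ and $\delta(\Theta_n^c)=\delta_n^+$.
\end{Lem}
\begin{proof}
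Suppose that a reduced path of length greater than $\delta_n$ in $\Theta_n$ spells the same word as a path in $\Theta_m$. By Theorem \ref{osajda}, $m=n$ and the two paths have the same image in $B_n$. So some $f\in F_n$ carries the first to the second.

Suppose moreover that the paths are longer than $\delta_n^+$, and that they spell the same word in $\Theta_n^c$ and $\Theta_n^{c'}$. Then $c'\circ f-c\in C_n$ vanishes on the first path. By (C2), $c'\circ f=c$, so $f$ is an isomorphism $\Theta_n^c\to\Theta_n^{c'}$.
\end{proof}

Let $Y_N$ be the Cayley graph of $\Gamma(\mcR_N)$, and let $X_N$ be the Cayley graph of $\Gamma_N^+:=\Gamma(\mcR_N^+)$. Forgetting the second component of the labels gives a map $\pi:X_N\to Y_N$. A relator coming from $\Theta_n$ or $\Theta_n^c$ is said to have \emph{index $n$}. By Theorem \ref{osajda}:
\begin{itemize}
\item[(T)] If $n>N$, a path in $Y_N$ or $X_N$ is transverse as soon as its $S$-labels spell the word of a reduced path in $B_n$.
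\end{itemize}

\subsection{A compact group of symmetries}
A function $k:E(Y_N)\to A$ is a \emph{codeword on a relator} $\Theta$ of index $n$ if its pullback under an isomorphism $\Theta_n\to\Theta$ lies in $C_n$. This does not depend on the isomorphism, since the proof of Lemma \ref{families} shows that every automorphism of the labelled graph $\Theta_n$ comes from $F_n$. In the manner of Tanner's graph codes \cite{Ta81}, we define the compact abelian group
$$K_N=\{k\in A^{E(Y_N)}: k\text{ is a codeword on every relator}\}.$$
It is invariant under translations of $Y_N$. The next lemma shows that it is large.

\begin{Lem}\label{extension}
Let $r\ge0$, and let $k_0:E(Y_N)\to A$ be a codeword on every relator $\Theta$ with $t(\Theta)<r$. Then some $k\in K_N$ agrees with $k_0$ on the ball of radius $r$ around $1$, and on every transverse path starting at $1$.
\end{Lem}
\begin{proof}
Call an edge of a relator $\Theta$ an \emph{output} of $\Theta$ if both its endpoints are deep in $\Theta$. By (D1), an edge is an output of at most one relator. By Lemma \ref{geometry}(2), the other edges of $\Theta$ lie within distance $3\delta(\Theta)+1\le4\delta(\Theta)$ of a vertex of $\Theta$ nearest to $1$. So by (C1), any function can be made a codeword on $\Theta$ by changing it only on the outputs of $\Theta$.

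As $\delta_n\to\infty$, only finitely many relators have a given value of $t(\Theta)$. Start with $k_0$, go through the relators in non-decreasing order of $t(\Theta)$, and make such a change whenever it is needed. An output of $\Theta$ cannot lie in an earlier relator $\Theta'$, because $t(\Theta')\le t(\Theta)$ would make it an output of $\Theta'$ as well. So earlier relators are not disturbed, each edge is changed at most once, and we obtain $k\in K_N$.

Only outputs of relators with $t(\Theta)\ge r$ were changed. These lie outside the ball of radius $r$, and by (D2) on no transverse path starting at $1$.
\end{proof}

For an edge $e$ of $X_N$, let $a(e)\in A$ be the second component of its label.

\begin{Def}
We define $G_N$ as the set of graph automorphisms $g$ of $X_N$ that preserve orientations and $S$-labels, and for which there is $k_g\in K_N$ with
$$a(ge)=a(e)+k_g(\pi e),\qquad e\in E(X_N).$$
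\end{Def}

Such a $g$ covers a translation $\bar g$ of $Y_N$. It follows that $G_N$ is a group, with $k_{gg'}=k_{g'}+k_g\circ\bar g'$. The elements with $k_g=0$ form the subgroup $\Gamma_N^+$. We give $G_N$ the topology of pointwise convergence.

\begin{Prop}\label{group}
The map $g\mapsto k_g$ identifies the stabiliser of $1$ in $G_N$ with $K_N$. Consequently, $G_N=\Gamma_N^+K_N$ is a second countable, compactly generated, unimodular, totally disconnected locally compact group, and $\Gamma_N^+$ is a uniform lattice in $G_N$.
\end{Prop}
\begin{proof}
An element of the stabiliser is determined by $k_g$. Conversely, let $k\in K_N$, and consider a word $w=(s_1,a_1)^{\epsilon_1}\cdots(s_m,a_m)^{\epsilon_m}$. Let $e_1,\dots,e_m$ be the edges of the path from $1$ in $Y_N$ that spells $s_1^{\epsilon_1}\cdots s_m^{\epsilon_m}$. Define $k\cdot w$ by replacing each $a_i$ with $a_i+k(e_i)$.

Inserting a cancelling pair of letters in $w$ inserts a cancelling pair in $k\cdot w$. Inserting the word of a closed path in $\Theta_n^c$, with $n\le N$, inserts the word of a closed path in $\Theta_n^{c+c'}$, where $c'\in C_n$ is a pullback of $k$. So we obtain a continuous action of $K_N$ on $X_N$, and $k$ acts as an element $g\in G_N$ with $g1=1$ and $k_g=k$.

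Thus $G_N$ acts on a connected locally finite graph with compact open stabilisers, and $\Gamma_N^+$ acts simply transitively on the vertices. The remaining claims follow, since a group with a lattice is unimodular.
\end{proof}

\begin{Lem}\label{orbits}
Let $n>N$, and let $g\in\Gamma_N^+$ be represented by the word of a reduced path of length $m$ in some $\Theta_n^c$. Then the $K_N$-orbit of the vertex $g\in X_N$ has $q^m$ elements.
\end{Lem}
\begin{proof}
By (T) and Lemma \ref{extension} with $r=0$, the elements of $K_N$ take arbitrary values along the corresponding path from $1$ in $Y_N$. So the orbit is represented by all $q^m$ words with the same $S$-labels as the given one. By (T) and Lemma \ref{geometry}(1), these words represent distinct vertices of $X_N$.
\end{proof}

We write $G,K,\Gamma^+,X,Y$ for $G_\infty,K_\infty,\Gamma^+_\infty,X_\infty,Y_\infty$. Pulling back along the covering $Y_N\to Y$, we view $K$ as a subgroup of $K_N$.

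\section{Exactness of the reduced $C^*$-algebra}\label{secexact}

\subsection{Local approximation}

\begin{Def}
We call a finite $N\ge1$ $r$-adapted if:
\begin{enumerate}
\item every word of length at most $r$ that is trivial in $\Gamma^+$ is trivial in $\Gamma_N^+$;
\item every element of $K_N$ agrees with an element of $K$ on the ball of radius $r$ around $1$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{adapted}
Put $r'=r+\max\{\diam(\Theta_n):\delta_n\le r\}$, where $\max\emptyset=0$. If $\delta_{N+1}>2r'$, then $N$ is $r$-adapted. In particular, all sufficiently large $N$ are $r$-adapted.
\end{Lem}
\begin{proof}
Take a closed path of length at most $2r'+1$ in $X$ or $Y$. Joining its vertices to its starting point cuts it into geodesic triangles of perimeter at most $2r'+1$. By Lemma \ref{triangle}, a face of index $n$ in a diagram for such a triangle has at least $91\delta_n$ edges on the boundary. So $n\le N$, and the path lifts to a closed path in $X_N$ or $Y_N$. This proves (1). It also shows that $Y_N\to Y$ is an isomorphism between the balls of radius $r'$ around $1$.

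Let $k\in K_N$. Transport it to this ball in $Y$ and extend it by zero to a function $k_0$. A relator $\Theta$ of $Y$ with $t(\Theta)<r$ has index at most $N$ and lies in the ball. So $k_0$ is a codeword on it, and Lemma \ref{extension} gives (2).
\end{proof}

\subsection{Invariant operators}
Fix $u\ge1$, and let $\mathcal B_u$ be the edge set of the ball of radius $u$ in the Cayley tree of the free group on $S$. For $k\in K_N$ and a vertex $y\in Y_N$, let $k[y]\in A^{\mathcal B_u}$ be the pullback of $k$ under the morphism sending the centre of this ball to $y$. These patterns form a finite group $\mathcal P_{N,u}$, which does not depend on $y$. The formula
$$g(x,\phi)=(gx,\phi+k_g[\pi x])$$
defines a transitive action of $G_N$ on $X_N\times\mathcal P_{N,u}$.

Put $\mcH=\ell^2(\mathcal P_{N,u})\otimes\mathbb C^m$, and let $V(\phi)$ be the unitary on $\mcH$ given by translation by $\phi$. An operator $T$ on $\ell^2(X_N)\otimes\mcH$ is \emph{$G_N$-invariant} if
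\begin{equation}\label{invariance}
T(gx,gy)=V(k_g[\pi x])\,T(x,y)\,V(k_g[\pi y])^*,\qquad g\in G_N.
\end{equation}
In particular, $T(x,y)$ then depends only on $x^{-1}y\in\Gamma_N^+$.

For $N=\infty$, the stabiliser of $(1,0)$ is $U_u=\{k\in K:k[1]=0\}$. These compact open subgroups form a neighbourhood basis of the identity in $G$. We realise $C^*_r(G)$ in the right regular representation. Let $p_u\in C^*_r(G)$ be the projection onto $\ell^2(G/U_u)=\ell^2(X\times\mathcal P_{\infty,u})$.

Let $\mcE(u,R)\subseteq p_uC^*_r(G)p_u$ be the image of the $U_u$-bi-invariant functions supported in $\{g:|g1|\le R\}$. These spaces are finite-dimensional, increase with $u$ and $R$, and have dense union in $C^*_r(G)$. The space $\mcE(u,R)\otimes M_m$ is isometrically the space of $G$-invariant operators on $\ell^2(X)\otimes\mcH$ of propagation at most $R$.

Let $T$ be a $G_N$-invariant operator of finite propagation and let $H\le\Gamma_N^+$. We define a bounded operator $T_H$ on $\ell^2(H\backslash X_N)\otimes\mcH$ by
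$$T_H(Hx,Hy)=\sum_{g\in H}T(x,gy).$$
The map $T\mapsto T_H$ is a $*$-homomorphism. The next proposition is where the symmetries are used. Its last step is a spectral radius argument of the kind found in \cite{CHH88}.

\begin{Prop}\label{tempered}
Let $n>N$, and let $H\le\Gamma_N^+$ consist of the elements spelled by the closed paths at a fixed vertex of some $\Theta_n^c$. Then $\|T_H\|\le\|T\|$ for every $G_N$-invariant operator $T$ of finite propagation.
\end{Prop}
\begin{proof}
Fix a vertex $x\in X_N$, and let $U$ be the stabiliser of $(x,0)$ in $K_N$. It has finite index in $K_N$. Put $Q=(T^*T)^j$. By \eqref{invariance}, the operator $Q(x,y)Q(x,y)^*$ depends only on the $U$-orbit of $y$. The sum of these operators over all $y$ is at most $\|Q\|^2$. Hence
$$\|Q(x,y)\|\le|Uy|^{-1/2}\,\|T\|^{2j}.$$

Let $g\in H$ be spelled by a reduced path of length $l$, and let $b$ be the number of vertices in a ball of radius $|x|$. Every vertex in the $K_N$-orbit of $g$ is at distance $|x|$ from a vertex in the $K_N$-orbit of $gx$. By Lemma \ref{orbits},
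$$q^l\le b\,[K_N:U]\,|U(gx)|.$$
There are at most $(2|S|)^l$ paths of length $l$ from the fixed vertex, and $2|S|<\sqrt q$. Therefore
$$\big\|(T_H^*T_H)^j(Hx,Hx)\big\|\le\sum_{g\in H}\|Q(x,gx)\|\le\big(b\,[K_N:U]\big)^{1/2}\sum_{l\ge0}\Big(\frac{2|S|}{\sqrt q}\Big)^l\,\|T\|^{2j}.$$
The constant is finite and independent of $j$. So the spectral measure of $T_H^*T_H$ at any vector supported at $Hx$ is carried by $[0,\|T\|^2]$. As $x$ varies, these vectors span a dense subspace, and the result follows.
\end{proof}

\subsection{The main theorem}

\begin{Prop}\label{key}
Let $u,R\ge1$, $\varepsilon>0$ and $\rho=\rho(R,\varepsilon)$. Assume that $N$ is $r$-adapted for $r=4(\rho+R)+u$. Let $\mathcal Z$ be the finite collection of sets $\mathcal N_\rho(\Theta)$, where $\Theta$ runs over the relators of $X$ that contain $1$ and have index at most $N$. Then, for all $m$ and all $T\in\mcE(u,R)\otimes M_m$,
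$$\|T\|\le(1+\varepsilon)^2\max_{Z\in\mathcal Z}\|1_ZT1_Z\|.$$
\end{Prop}
\begin{proof}
\emph{Step 1: lifting $T$.} By adaptedness, $\mathcal P_{N,u}=\mathcal P_{\infty,u}$, and the quotient map $\Gamma_N^+\to\Gamma^+$, $x\mapsto\dot x$, is bijective on balls of radius $R$. Define an operator $\widetilde T$ on $\ell^2(X_N)\otimes\mcH$ by
$$\widetilde T(x,y)=\begin{cases}T(\dot x,\dot y)&\text{if }d(x,y)\le R,\\0&\text{otherwise.}\end{cases}$$
We claim that $\widetilde T$ is $G_N$-invariant. It is $\Gamma_N^+$-invariant, so it suffices to check \eqref{invariance} for $g=k\in K_N$, $x=1$ and $|y|\le R$. In that case, the identity involves only the values of $k$ on the ball of radius $R+u$. We may therefore replace $k$ by an element of $K$, and the claim follows from the $G$-invariance of $T$.

\emph{Step 2: comparison near a relator.} Let $\Theta\ni1$ be a relator of $X$, of any index. Let $H\le\Gamma_N^+$ consist of the elements spelled by the closed paths in $\Theta$ at $1$. We have a covering $H\backslash X_N\to X$, and $\Theta$ lifts to a subgraph $\Theta'$ of $H\backslash X_N$.

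This covering is injective on $\mathcal N_{\rho+R}(\Theta')$. Indeed, let $x_1,x_2$ in this set have the same image. Join them to vertices $v_1,v_2\in\Theta'$ by paths of length at most $\rho+R$. Since $\Theta$ is isometrically embedded in $X$, there is a path in $\Theta'$ from $v_1$ to $v_2$ of length at most $2(\rho+R)$. We obtain a path from $x_1$ to $x_2$ of length at most $r$ whose word is trivial in $\Gamma^+$. This word is then trivial in $\Gamma_N^+$, so $x_1=x_2$.

It follows that the covering identifies $\mathcal N_\rho(\Theta')$ with $\mathcal N_\rho(\Theta)$, and that under this identification
\begin{equation}\label{compare}
1_{\mathcal N_\rho(\Theta)}\,T\,1_{\mathcal N_\rho(\Theta)}=1_{\mathcal N_\rho(\Theta')}\,\widetilde T_H\,1_{\mathcal N_\rho(\Theta')}.
\end{equation}

\emph{Step 3: localising twice.} If $\Theta$ has index at most $N$, then $H$ is trivial. Otherwise, Proposition \ref{tempered} applies. In both cases, the operator \eqref{compare} has norm at most $\|\widetilde T\|$. Every relator has a translate containing $1$, so Proposition \ref{localisation} on $X$ gives
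$$\|T\|\le(1+\varepsilon)\|\widetilde T\|.$$
Up to translation, the relators of $X_N$ are the lifts $\Theta'$ of the relators $\Theta\ni1$ of index at most $N$. So Proposition \ref{localisation} on $X_N$ and \eqref{compare} give
$$\|\widetilde T\|\le(1+\varepsilon)\max_{Z\in\mathcal Z}\|1_ZT1_Z\|.$$
Combining the two inequalities finishes the proof.
\end{proof}

\begin{Theorem}\label{main}
The $C^*$-algebra $C^*_r(G)$ is exact. The group $G$ and its uniform lattice $\Gamma^+$ are not exact.
\end{Theorem}
\begin{proof}
Apply Proposition \ref{key} with $u=R=i$ and $\varepsilon=1$. The sets $Z\in\mathcal Z$ are finite, so $T\mapsto\bigoplus_{Z\in\mathcal Z}1_ZT1_Z$ is a complete contraction from $\mcE(i,i)$ into a matrix algebra. These maps satisfy the hypothesis of Lemma \ref{criterion}, so $C^*_r(G)$ is exact.

By (S1), the Cayley graph $X$ contains isometric copies of the $6$-regular graphs $\Theta_n$, whose girths tend to infinity. So $\Gamma^+$ is not exact by (E2), and $G$ is not exact by (E1).
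\end{proof}

\begin{Cor}\label{consequences}
Although $C^*_r(G)$ is exact, the following statements hold:
\begin{enumerate}
\item $C^*_r(\Gamma^+)$ and $C(G/\Gamma^+)\rtimes_rG$ are not exact.
\item $G$ has no topologically amenable action on a non-empty compact space.
\end{enumerate}
\end{Cor}
\begin{proof}
The first algebra in (1) is not exact by (E2), and the second is Morita equivalent to it. An action as in (2) would make $G$ exact by \cite[Theorem 7.2]{AD02}.
\end{proof}

\section{The completely contractive approximation property}\label{secccap}

So far, we were free to replace $(B_n)$ by a subsequence and to shrink the subgroups $\Lambda_n$. We now use this freedom, together with two known results. Here \emph{virtually special} means that a subgroup of finite index is the fundamental group of a compact special cube complex.
\begin{itemize}
\item Wise's malnormal special quotient theorem \cite{Wis21,AGM16}: let $H_1,\dots,H_l$ be a malnormal collection of quasiconvex subgroups of a virtually special hyperbolic group. Then there are finite index subgroups $\dot H_i\le H_i$ such that, for all finite index normal subgroups $H_i'\trianglelefteq H_i$ contained in $\dot H_i$, the quotient by the normal closure of $\bigcup_iH_i'$ is virtually special.
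\item A virtually special group acts properly on a finite-dimensional CAT(0) cube complex. By \cite{GH10}, the constant function $1$ on it is therefore a pointwise limit of finitely supported Herz--Schur multipliers of norm at most $1$.
\end{itemize}

\begin{Lem}\label{special}
If $\Gamma_{n-1}^+$ is virtually special, then $\Lambda_n$ can be chosen so that $\Gamma_n^+$ is virtually special.
\end{Lem}
\begin{proof}
The relators of $X_{n-1}$ have bounded size, and by Lemma \ref{triangle} every face in a diagram for a geodesic triangle meets at least two sides. So $\Gamma_{n-1}^+$ is hyperbolic.

For $c\in C_n$, label the tree $\widetilde B_n$ by $S^+$ using $c$. Call the image of a morphism from such a tree to $X_{n-1}$ a \emph{sheet}. There are finitely many sheets up to translation. By (T) and Lemma \ref{geometry}(1), they are convex, isometrically embedded trees. The stabiliser of a sheet is the automorphism group of the labelled tree, that is, the stabiliser of $c$ in $F_n$. So it is free, acts cocompactly on the sheet, and is quasiconvex. By the proof of Lemma \ref{families}, distinct sheets share no segment longer than $\delta_n^+$.

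Suppose that $g\ne1$ stabilises two sheets. It has an axis in each, and these axes are within some distance $R\ge1$ of each other. Take $x,y$ far apart on the first axis, and $x',y'$ on the second with $d(x,x'),d(y,y')\le R$. Both axes are transverse. By Lemma \ref{geometry}(3), a geodesic from $x$ to $y'$ therefore contains all but at most $4R$ edges of each of the segments $[x,y]$ and $[x',y']$. So the two sheets share arbitrarily long segments, and they coincide.

Hence the stabilisers $H_i$ of representatives of the translation classes of sheets form a malnormal collection. View each $H_i$ as a finite index subgroup of $F_n$, and choose $\Lambda_n$ inside all the subgroups $\dot H_i$. Then $\Gamma_n^+$ is the quotient of $\Gamma_{n-1}^+$ by the normal closure of these copies of $\Lambda_n$, and Wise's theorem applies.
\end{proof}

\begin{Theorem}\label{ccap}
The group $G$ can be chosen so that $C^*_r(G)$ has the completely contractive approximation property.
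\end{Theorem}
\begin{proof}
We choose the graphs inductively, starting from the free group $\Gamma_0^+$. Suppose that the first $N$ graphs, codes and covers have been chosen, with $\Gamma_N^+$ virtually special by Lemma \ref{special}. Take a finitely supported Herz--Schur multiplier $\varphi$ on $\Gamma_N^+$ of norm at most $1$, with $|\varphi-1|\le1/N$ on the ball of radius $N$. Using the invariant probability measure, put
$$\phi_N(x,y)=\int_{\Gamma_N^+\backslash G_N}\varphi\big((gx)^{-1}(gy)\big)\,dg,\qquad x,y\in X_N.$$
This is a $G_N$-invariant Schur multiplier of norm at most $1$. It has some finite propagation $R_N\ge N$, and $|\phi_N(x,y)-1|\le1/N$ when $d(x,y)\le N$.

Put $\rho_N=\rho(R_N,1/N)$. By Lemma \ref{adapted}, we can take $B_{N+1}$ so far along Osajda's sequence that $N$ is $(4(\rho_N+R_N)+N)$-adapted, whatever the later choices are. This completes the induction.

By adaptedness, $\phi_N$ descends to a $G$-invariant kernel $\dot\phi_N$ on $X$ of propagation at most $R_N$. Define a finite rank map
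$$\Phi_N:C^*_r(G)\to\mcE(N,R_N),\qquad\Phi_N(T)(x,y)=\dot\phi_N(x,y)\,(p_NTp_N)(x,y).$$
Let $\mathcal Z$ be as in Proposition \ref{key}, with $u=N$, $R=R_N$ and $\varepsilon=1/N$. By Step 2 of that proof, the restriction of $\dot\phi_N$ to $Z\times Z$, for $Z\in\mathcal Z$, is a restriction of $\phi_N$. It is therefore a completely contractive Schur multiplier. Proposition \ref{key} now gives $\|\Phi_N\|_{\mathrm{cb}}\le(1+1/N)^2$.

If $T\in\mcE(i,i)$ is given by a function $f$ on $G$, then $\|\Phi_N(T)-T\|\le\|f\|_1/N$ for $N\ge i$. So the finite rank complete contractions $(1+1/N)^{-2}\Phi_N$ converge to the identity of $C^*_r(G)$ in the point-norm topology.
\end{proof}

\end{document}
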